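\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\s}{\sigma}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{The threshold of static chaos in mean-field spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
Short title: The threshold of static chaos
\end{center}

\begin{abstract}
We determine how many couplings of a mean-field spin glass must change sign
for its equilibrium state to be lost. Each coupling of a system of $N$ spins
is reversed with probability $r$. For the finite connectivity (Viana--Bray)
model we prove that the overlap between the original and the perturbed system
vanishes as soon as $Nr\to\infty$, so that any diverging number of reversed
bonds is enough. This holds at every positive temperature, and also at zero
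temperature for continuous couplings such as Gaussian ones. Earlier proofs
required $r\gg1/\log N$, and our threshold is optimal in the spin-glass phase.
It follows that replica symmetry is broken throughout that phase. For the
Sherrington--Kirkpatrick model we obtain the same threshold and show that the
chaos parameter converges to a function of $Nr$. In both models this replaces
the scaling variable $Nr^2$ proposed by Azcoiti, Follana and Ritort.
\end{abstract}

\section{Introduction}

Mean-field theory predicts that a spin glass at low temperature has many
equilibrium states which look completely different, although their total free
energies differ by amounts of order one \cite{MPV}. A perturbation which
shifts these free energies by slightly more than order one should then replace
the dominant states by unrelated ones. Sensitivity of this kind is called
static chaos \cite{BM,KONDOR}. The size of the smallest perturbation which
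produces it is a quantitative test of the whole picture.

Azcoiti, Follana and Ritort \cite{AFR} studied the perturbation in which every
coupling is reversed with probability $r$. A replica calculation in the
Gaussian approximation led them to predict chaos for every $r>0$ in the
Sherrington--Kirkpatrick (SK) model, with a crossover governed by $Nr^2$ below
the critical temperature. They proposed the same law for the finite
connectivity (FC) model of Viana and Bray \cite{VB}, and compared it with
simulations. Later work pointed to a smaller threshold. The numerical study of
Krzakala and Bouchaud \cite{KB} and the replica calculation of Aspelmeier
\cite{ASP} both place the onset of chaos at what is here $r\sim1/N$.

The rigorous results known to us stop well short of this scale. They concern
Gaussian or resampling perturbations, and we quote them in terms of the
equivalent value of $r$. For the SK model, Chatterjee \cite{CH09} proved chaos
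when $r\gg1/\log N$ and related it to the variance of the free energy. Recent
bounds on this variance \cite{ALVAR}, and the determination of its order
$N^{1/3}$ \cite{OAI}, extend the range to $r\gg N^{-2/3}$. For diluted models,
Chen and Panchenko \cite{CPDIL} treated the limit of large connectivity. Chen,
Kim and Sen \cite{CKS} then proved chaos at any connectivity for
$r\gg1/\log N$. They used an observation of Chatterjee \cite{CH23}: every term
in the orthogonal expansion of $\av{\s_i\s_j}$ in the couplings contains a
path from $i$ to $j$. This observation alone cannot give more, because
distances in the random lattice are of order $\log N$.

We will show that the threshold is $r\sim1/N$ in both models. Our main result
concerns the FC model, where we prove that the mean square overlap between the
two systems is at most $C(\log Nr)^{-\gamma}$ at every positive temperature.
The number of reversed bonds known to suffice thus drops from $N/\log N$ to
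any quantity which diverges with $N$. The new idea is to count the branch
points of the diagrams in the expansion of the free energy, rather than their
length. A diagram with much fewer than $N$ bonds can hardly branch, because
small subgraphs of a random lattice are sparse. On the other hand, a cavity
computation shows that an overlap which survives the perturbation forces these
diagrams to branch at a positive rate. The proof is elementary and uses no
solution of the model. The SK case needs a different argument, which relies on
the recent determination of its overlap structure by Aronow and Lopatto
\cite{AL}.

Section 2 defines the models and the expansion. Chaos in the FC model is
proved in section 3, where the results are eqs.~(\ref{main}) and
(\ref{mainzero}). The SK model is treated in section 4, with the result
eq.~(\ref{mainsk}). In section 5 we show that the threshold is optimal, derive
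the scaling law, and draw the consequences for the equilibrium states. Section
6 collects the conclusions and the questions left open.

\section{Chaos and the expansion in the signs}

The Hamiltonian is
\begin{equation}
H[\s]=-\sum_{i<j}J_{ij}\s_i\s_j,\qquad \s\in\{-1,1\}^N,
\end{equation}
with independent couplings. In the SK model they are centred Gaussian
variables of variance $1/N$. In the FC model of mean connectivity $c>0$, a
coupling vanishes with probability $1-c/N$ and is otherwise drawn from a fixed
law $p$. We assume that $p$ is symmetric, has no atom at zero, and has a
finite second moment $\Delta$. This includes the case $J=\pm1$ simulated in
\cite{AFR}. The pairs with nonzero coupling are the \emph{bonds}, and they
form the \emph{lattice}.

We write $\E$ for the disorder average and $\av{\cdot}$ for the thermal
average at temperature $T=1/\beta$. At $T=0$ the latter is the uniform average
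over the ground states. We abbreviate $\av{\s_1\s_2}$ by $\av{12}$, and
similarly for four spins. Constants $C$ may change from line to line and may
depend on $c$, $p$ and $\beta$, but not on $N$ or $r$.

The perturbed couplings $J'$ are obtained by reversing each sign independently
with probability $r\in[0,\frac12]$. Given $J$ and $J'$, we draw $\s$ and
$\tau$ independently from the two Gibbs measures and denote this average by
$\av{\cdot}_r$. The overlap, its mean square and the chaos parameter are
\begin{equation}
q=q(\s,\tau)=\frac1N\sum_i\s_i\tau_i,\qquad
Q_N(r)=\E\av{q^2}_r,\qquad a_N(r)=\frac{Q_N(r)}{Q_N(0)} .
\end{equation}
Throughout the paper we put $K=Nr$ and $\rho=1-2r$.

We use the Fourier expansion familiar from the theory of noise sensitivity
\cite{BKS}. For a bond $e$ write $J_e=s_ew_e$, with sign $s_e=\pm1$ and
modulus $w_e>0$. At fixed lattice and moduli, any function of the disorder can
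be written $A=\sum_S\hat A(S)\,s_S$. Here $S$ runs over the sets of bonds,
which we call \emph{diagrams}, and $s_S=\prod_{e\in S}s_e$. For square
integrable $A$ and $B$,
\begin{equation}
(A,B)_r:=\E\,[A(J)B(J')]=\E\sum_S\rho^{|S|}\hat A(S)\hat B(S).
\label{form}
\end{equation}
Hence $\|A\|_r=(A,A)_r^{1/2}$ is a seminorm. It does not increase with $r$,
and $\|A\|_r^2\le\E A^2$. Expanding the powers of $q$ and using the symmetry
between sites gives
\begin{equation}
Q_N(r)=\frac1N+\Bigl(1-\frac1N\Bigr)\|\av{12}\|_r^2,\qquad
Q_N(r)^2\le\E\av{q^4}_r\le\frac6N+\|\av{1234}\|_r^2 .
\label{moments}
\end{equation}
In particular $Q_N(r)$ does not increase with $r$.

For a set $\Gamma$ of bonds, let $D_\Gamma A$ be the average of $s_\Gamma A$
over the signs in $\Gamma$. This operator selects the diagrams which contain
$\Gamma$:
\begin{equation}
D_\Gamma A=\sum_{S\supseteq\Gamma}\hat A(S)\,s_{S\setminus\Gamma}.
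\label{deriv}
\end{equation}

We will expand $F=\beta^{-1}\log\sum_\s\exp(-\beta H[\s])$, which at $T=0$
means $F=\max_\s(-H[\s])$. It has two elementary properties. First, $F$ does
not change when all the signs at one site are reversed. As in
\cite{CH23,CKS}, this gauge invariance restricts the diagrams: $\hat F(S)=0$
unless $S$ is \emph{even}, meaning that every site has even degree in $S$.
Second, $|D_eF|\le w_e$ for every bond. Parseval's identity then gives
\begin{equation}
\sum_S|S|\,\hat F(S)^2\le\sum_ew_e^2 .
\label{poincare}
\end{equation}
Since $k\rho^k\le k\exp(-2rk)\le1/(2r)$, we obtain in both models
\begin{equation}
\E\sum_S|S|^2\rho^{|S|}\hat F(S)^2\le\frac{CN^2}{K}.
\label{twobond}
\end{equation}

Upper bounds on $Q_N(r)$ carry over to the two perturbations used in
\cite{CKS}. To see this, write $J_e=\varphi(g_e)$ with $\varphi$ odd and $g_e$
standard Gaussian. At fixed lattice, expand $\av{12}$ in Hermite polynomials
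of degrees $(n_e)$. Sign reversal damps a term by $\rho$ raised to the number
of odd $n_e$. For resampling with probability $1-\rho$, the exponent is the
number of nonzero $n_e$. For Gaussian noise of correlation $\rho$, it is
$\sum_en_e$. The first exponent is the smallest of the three.

\section{Chaos in the finite connectivity model}

We first bound the weight of the branch points from above. We then compute the
same weight by attaching small graphs to the system, and compare. In this
section $K\ge2$.

\subsection{Small diagrams have few branch points}

We need a slightly enlarged lattice, with $n$ sites, $N\le n\le2N$, and the
same bond probability $c/N$. Eqs.~(\ref{poincare}) and (\ref{twobond}) hold
for it as well. Let $b(S)$ be the number of sites of degree at least four in
$S$. If $S$ is even and touches $v$ sites, summing the degrees gives
$2|S|\ge2(v-b(S))+4b(S)$, that is,
\begin{equation}
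b(S)\le|S|-v .
\label{excess}
\end{equation}

The right side is controlled by a standard first moment estimate. Put
$c_1=3\max(c,1)$ and suppose that $K\ge c_1^4$. Let $v\le nK^{-1/2}$ and
$k>v$. The probability that some set of $v$ sites spans at least $k$ bonds is
at most
\begin{equation}
\binom nv\binom{v(v-1)/2}{k}\Bigl(\frac cN\Bigr)^k
\le\Bigl(\frac{3n}{v}\Bigr)^v\Bigl(\frac{c_1v}{n}\Bigr)^k
\le(3c_1)^v\,K^{-(k-v)/4}.
\label{union}
\end{equation}
Set $\eta=8\log(6c_1)/\log K$ and let $k$ be the least integer larger than
$(1+\eta)v$. Then $k-v\ge\max(1,\eta v)\ge(1+\eta v)/2$, so
eq.~(\ref{union}) is at most $K^{-1/8}2^{-v}$. We now sum over $v$. Outside an
event of probability $K^{-1/8}$, every set of $v\le nK^{-1/2}$ sites spans at
most $(1+\eta)v$ bonds.

Let $Y$ be the maximum of $\rho^{|S|}b(S)/|S|$ over the nonempty even
diagrams, with $Y=0$ if there are none. It depends only on the lattice, and
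$Y\le1$. Outside the exceptional event, eq.~(\ref{excess}) gives
$b(S)\le\eta|S|$ whenever $|S|\le nK^{-1/2}$. Larger diagrams have
$\rho^{|S|}\le\exp(-2\sqrt K)$. Therefore
\[
\E Y^2\le\eta^2+\exp(-4\sqrt K)+K^{-1/8}\le\frac{C}{(\log K)^2}.
\]
After enlarging $C$, the last bound also holds for $2\le K<c_1^4$. The total
number $M$ of bonds satisfies $\E M^2\le CN^2$. From eq.~(\ref{poincare}) and
the Cauchy--Schwarz inequality we conclude that, at every $T\ge0$,
\begin{equation}
\E\sum_Sb(S)\,\rho^{|S|}\hat F(S)^2\le\Delta\,\E[YM]\le\frac{CN}{\log K}.
\label{branch}
\end{equation}

\subsection{Probing the diagrams}

Fix an interval $I\subset(0,\infty)$ which contains the modulus of a bond with
probability $\alpha>0$. A \emph{probe} is a graph $\Gamma$ with $k$ bonds,
four terminals labelled $1,2,3,4$, and $m$ inner vertices, such that every
bond touches an inner vertex. We use two probes.
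\begin{itemize}
\item The \emph{star} has a centre joined to the four terminals by disjoint
chains of $\ell\ge1$ bonds. Here $k=4\ell$ and $m=4\ell-3$.
\item The \emph{pair} consists of two disjoint chains of $\ell\ge2$ bonds, one
from $1$ to $2$ and one from $3$ to $4$. Here $k=2\ell$ and $m=2\ell-2$.
\end{itemize}

Assume $N\ge\max(6,2c,m)$ and take the lattice with $n=N+m$ sites. An
injective map from the vertices of $\Gamma$ to the sites is a \emph{copy} of
$\Gamma$ if two conditions hold. The bonds of the lattice which touch the
images of the inner vertices must be exactly the images of the bonds of
$\Gamma$, and their moduli must lie in $I$. Neither condition involves the
signs. Let $n_\Gamma(S)$ be the number of copies whose bonds all belong to
$S$.

There are at least $(N/2)^{m+4}$ injective maps. Each is a copy with
probability at least
\[
(c\alpha/N)^k(1-c/N)^{mn}\ge(c\alpha/N)^k\exp(-4cm).
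\]
This event involves only the pairs which touch an inner vertex. Conditionally
on it, the other $N$ sites therefore form exactly the FC model with $N$ spins,
independent of the couplings of the probe. Summing over the maps and using
eq.~(\ref{deriv}), we find
\begin{equation}
\E\sum_Sn_\Gamma(S)\,\rho^{|S|}\hat F(S)^2\ge
\Bigl(\frac N2\Bigr)^{m+4}\Bigl(\frac{\rho c\alpha}{N}\Bigr)^k
\exp(-4cm)\,\inf_w\|D_\Gamma F\|_r^2 .
\label{probe}
\end{equation}
On the right side, $F$ refers to the $N$-spin model with the probe attached to
the spins $1,2,3,4$. The infimum is over the moduli $w\in I^k$ of the probe.
For each $w$, $D_\Gamma F$ is a function of the disorder of the $N$-spin
model, and the seminorm is taken in that model.

In a copy, the sites inside a chain have degree two in the lattice, so a chain
is determined by its first oriented bond. A copy of the star is thus
determined by its centre and an ordering of the four bonds at the centre,
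which gives $n_{\rm star}(S)\le24\,b(S)$. In the same way
$n_{\rm pair}(S)\le4|S|^2$. The power $m+4-k$ of $N$ in eq.~(\ref{probe}) is
one for the star and two for the pair. For $r\le\frac14$,
eqs.~(\ref{branch}) and (\ref{twobond}) now yield
\begin{equation}
\inf_w\|D_{\rm star}F\|_r^2\le\frac{C^\ell}{\log K},\qquad
\inf_w\|D_{\rm pair}F\|_r^2\le\frac{C^\ell}{K},
\label{small}
\end{equation}
where $C$ depends only on $c$, $\Delta$ and $\alpha$.

\subsection{Positive temperature}

Let $0<\beta<\infty$. Choose $I=[w_-,w_+]\subset(0,\infty)$ with $\alpha>0$,
and put $\theta_\pm=\tanh\beta w_\pm$. Summing over the spins inside chain
number $i$ replaces it by a factor $1+t_i\s\s'$ between its end spins, times a
constant independent of the signs. Here $t_i$ is the product of
$\tanh\beta J_e$ along the chain, so
$\theta_-^\ell\le|t_i|\le\theta_+^\ell$. A long chain acts as a weak bond,
even when all the couplings are $\pm1$.

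For the star we also sum over the central spin. Up to terms which do not
depend on the signs of the probe, we get
\begin{align}
\beta F&=\log\Bigl(1+\sum_{1\le i<j\le4}t_it_j\av{ij}
+t_1t_2t_3t_4\av{1234}\Bigr)&&\text{(star)},\\
\beta F&=\log\bigl(1+t_1\av{12}+t_2\av{34}+t_1t_2\av{1234}\bigr)
&&\text{(pair)}.
\end{align}
The thermal averages are those of the $N$-spin model without the probe. Both
expressions are analytic in the complex polydisc $|t_i|\le\frac14$ and are
bounded there by a universal constant.

Since $s_\Gamma$ is the product of the signs of the $t_i$, the operator
$D_\Gamma$ keeps the monomials which are odd in every $t_i$ and replaces $t_i$
by $|t_i|$. The coefficients of the lowest such monomials are
\begin{align}
U&=\av{1234}-\av{12}\av{34}-\av{13}\av{24}-\av{14}\av{23},\\
V_{12,34}&=\av{1234}-\av{12}\av{34}.
\end{align}
If $\theta_+^\ell\le\frac18$, Cauchy's estimates for the other coefficients
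give
\begin{equation}
\beta D_{\rm star}F=|t_1t_2t_3t_4|\,\bigl(U+O(\theta_+^{2\ell})\bigr),\qquad
\beta D_{\rm pair}F=|t_1t_2|\,\bigl(V_{12,34}+O(\theta_+^{2\ell})\bigr),
\end{equation}
uniformly in the disorder and in $w$. We divide by the products of the
$|t_i|$, which are at least $\theta_-^{4\ell}$, and apply eq.~(\ref{small}).
For some constant $C_1\ge3$ this gives
\begin{equation}
\|U\|_r+\|V_{12,34}\|_r\le C\theta_+^{2\ell}+\frac{C_1^\ell}{\sqrt{\log K}}.
\label{UV}
\end{equation}

Now $U$ subtracts three pairings from the four-spin correlation, while $V$
subtracts only one. They cannot both be small unless the correlation itself is
small, because
\begin{equation}
2\av{1234}=V_{12,34}+V_{13,24}+V_{14,23}-U .
\label{identity}
\end{equation}
The three terms $V$ have the same seminorm by symmetry. Hence
$\|\av{1234}\|_r$ is at most $\frac32$ times the right side of
eq.~(\ref{UV}).

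Take $\ell=\lfloor\log\log K/(4\log C_1)\rfloor$. Both terms in
eq.~(\ref{UV}) are then bounded by a constant times a negative power of
$\log K$. Since $N\ge K$, the conditions imposed on $\ell$ and $N$ hold once
$K$ exceeds a constant. Smaller $K$ are covered by enlarging $C$, and the
restriction $r\le\frac14$ is removed by using $Q_N(r)\le Q_N(r/2)$. With
eq.~(\ref{moments}) we have proved our main result.

\medskip\noindent
\emph{In the FC model, for every $c>0$, every law $p$ as in section 2 and
every $T>0$, there are constants $C$ and $\gamma>0$ such that}
\begin{equation}
Q_N(r)\le\frac{C}{(\log Nr)^{\gamma}}\qquad
\text{\emph{whenever }}\ \frac2N\le r\le\frac12 .
\label{main}
\end{equation}

\subsection{Zero temperature}

At $T=0$ a long chain is no longer a weak bond. We assume instead that $p$ has
a bounded density and that zero belongs to its support, as in the Gaussian
case. Almost surely the ground state is then unique, up to the reversal of
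connected components of the lattice. For $c\le1$ all components have $o(N)$
sites and $Q_N(0)\to0$, so we take $c>1$. There is then a single giant
component, and all the others have $o(N)$ sites.

We need one more fact about random graphs \cite[Theorem 3.9]{BJR}. For every
$\epsilon>0$ there is a $\delta>0$ such that, with probability tending to one,
the deletion of any set of at most $\delta N$ bonds leaves a component which
contains all but $\epsilon N$ sites of the giant one.

Fix $h>0$. Call two sites $i,j$ of the same component a \emph{soft} pair if
some configuration, with energy at most $5h$ above the ground state, reverses
the ground state value of $\s_i\s_j$. For a bond $e=ij$, the lowest energies
with $\s_i\s_j=1$ and with $\s_i\s_j=-1$ differ by $2|J_e-J_e^*|$, where
$J_e^*$ depends only on the other couplings. A bond is therefore soft with
probability at most $Ch$. By Markov's inequality, there are more than
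$\delta N$ soft bonds with probability at most $Ch/\delta$.

Two sites joined by a path of bonds which are not soft do not form a soft
pair. Deleting the soft bonds and using the fact quoted above, we find
\begin{equation}
\omega(h):=\limsup_{N\to\infty}\Prob(\text{the pair }1,2\text{ is soft})
\le2\epsilon+Ch/\delta .
\end{equation}
Since $\epsilon$ is arbitrary, $\omega(h)\to0$ as $h\to0$.

We use the star with $\ell=1$ and $I=[h,21h/20]$. There are arbitrarily small
$h$ for which $\alpha>0$. With couplings $J_1,\dots,J_4$ on the star,
\[
F=\max_\s\Bigl(-H[\s]+\Bigl|\sum_{i\le4}J_i\s_i\Bigr|\Bigr).
\]
The second term lies between $0$ and $5h$. If no pair of terminals is soft, a
maximizer must therefore keep the ground state orientation of the terminals
within each component. Components can be reversed at no cost, so in that case
\begin{equation}
F=-H[\s]+\sum_{\mathcal C}\Bigl|\sum_{i\in\mathcal C,\ i\le4}J_i\s_i\Bigr|,
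\end{equation}
where $\s$ is any ground state and $\mathcal C$ runs over the components.

It follows that $D_{\rm star}F=0$ unless the four terminals lie in one
component. When they do, $D_{\rm star}F=-\lambda\,\s_1\s_2\s_3\s_4$, with
\begin{equation}
\lambda=-\frac1{16}\sum_{s\in\{-1,1\}^4}s_1s_2s_3s_4\Bigl|\sum_is_iw_i\Bigr|
\ge\frac{3h}{10}.
\end{equation}
Indeed $\lambda=h/2$ when all $w_i=h$, and moving the $w_i$ within $I$ changes
$\lambda$ by at most $4h/20$.

Thus $D_{\rm star}F=-\lambda\av{1234}$ except in two cases. Either some pair
of terminals is soft, or the terminals split two and two between different
components. The second case has probability tending to zero, since only one
component is macroscopic. In all cases $|D_{\rm star}F|/\lambda$ is bounded by
a universal constant. Eq.~(\ref{small}) gives, at fixed $K$,
\[
\limsup_{N\to\infty}\|\av{1234}\|_{K/N}\le
C\sqrt{\omega(h)}+\frac{C(h)}{\sqrt{\log K}} .
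\]
We let $K\to\infty$, then $h\to0$, and use eq.~(\ref{moments}).

\medskip\noindent
\emph{In the FC model at $T=0$, if $p$ also has a bounded density and zero
belongs to its support, then for every $c>0$}
\begin{equation}
\lim_{K\to\infty}\limsup_{N\to\infty}Q_N(K/N)=0 .
\label{mainzero}
\end{equation}

\section{Chaos in the SK model}

The complete graph has no sparsity to exploit. Here we start from a weak form
of chaos, namely that the square of the overlap between the two systems has
small thermal fluctuations. For Gaussian perturbations this is due to
Chatterjee \cite{CH08}; see also \cite{CPWEAK}. The strategy of combining weak
chaos with information on the Parisi measure comes from Chen and Panchenko
\cite{CP}. We derive the weak form for sign reversals and show that it already
implies chaos at the scale $1/N$. We fix $1<\beta<\infty$.

Derivatives of $F$ with respect to the couplings are joint thermal cumulants
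of the corresponding products $\s_i\s_j$, multiplied by powers of $\beta$. The
expansion of a cumulant over partitions bounds one of order $k$ by $2^kk!$.
Let $\kappa_k$ be the joint cumulant of
$\s_1\s_2,\s_3\s_4,\dots,\s_{2k-1}\s_{2k}$. Thus $\kappa_1=\av{12}$ and
$\kappa_2=V_{12,34}$.

For a smooth function $A$, the quantity $D_\Gamma A$ equals
$\prod_{e\in\Gamma}w_e$ times the mean of the mixed derivative of $A$ over the
box $\prod_{e\in\Gamma}[-w_e,w_e]$. For $\Gamma=\{12,34\}$ this gives
\begin{equation}
D_\Gamma F=\beta\,w_{12}w_{34}\bigl(\kappa_2^0+O(w_{12}+w_{34})\bigr),\qquad
\kappa_2^0=\kappa_2+O(w_{12}+w_{34}),
\label{box}
\end{equation}
where $\kappa_2^0$ is evaluated at $J_{12}=J_{34}=0$. It is independent of
these two couplings, so
$\|D_\Gamma F\|_r=\beta N^{-1}(\|\kappa_2\|_r+O(N^{-1/2}))$. Summing over the
ordered pairs of disjoint bonds, we see that the left side of
eq.~(\ref{twobond}) is at least
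$\binom N2\binom{N-2}2\rho^2\|D_\Gamma F\|_r^2$. Hence
$\|\kappa_2\|_r\le CK^{-1/2}$ for $r\le\frac14$.

Let $\s^1,\s^2,\dots$ be replicas of the original system and let $\tau$ be
drawn from the perturbed one. The Cauchy--Schwarz inequality for the form
(\ref{form}) gives
\begin{equation}
\E\bigl\langle\bigl(q(\s^1,\tau)^2-q(\s^2,\tau)^2\bigr)^2\bigr\rangle_r
=\frac2{N^4}\sum_{i,j,k,l}\bigl(V_{ij,kl},\av{ijkl}\bigr)_r
\le2\|\kappa_2\|_r+\frac{12}N\le\frac C{\sqrt K}.
\label{weak}
\end{equation}
So $\tau$ has nearly the same square overlap with all the replicas. If many of
them are almost orthogonal, this common value must be small.

The existence of such replicas follows from two known results. Put
$q_{ab}=q(\s^a,\s^b)$ and let $\mu$ be the Parisi measure.
\begin{itemize}
\item The support of $\mu$ contains zero \cite{AC}, and for $\beta>1$ it is an
interval $[0,q_\beta]$ with $q_\beta>0$ \cite{LOP}.
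\item Under $\E\av{\cdot}$, the array $(|q_{ab}|)_{a<b}$ converges in law to
the overlap array of the Ruelle probability cascade of $\mu$. If
$x=\mu([0,u])$ lies in $(0,1)$, the relation $|q_{ab}|>u$ divides the replicas
of the limiting array into classes whose frequencies have the
Poisson--Dirichlet law ${\rm PD}(x,0)$
\cite[Theorem 1.2 and Corollary 1.5]{AL}.
\end{itemize}
For $0<u<q_\beta$ there are therefore infinitely many classes, almost surely.

Fix such a $u$ and an integer $j$. We can choose $L$ so that, for all large
$N$, the following event has probability at least $1-u$: among
$\s^1,\dots,\s^L$ there are $j$ replicas whose mutual overlaps are all less
than $2u$ in absolute value. The overlap matrix of these $j$ replicas has norm
at most $1+2ju$. The sum of their square overlaps with any $\tau$ is at most
this norm, so one of them has $q(\s^a,\tau)^2\le1/j+2u$. On this event,
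\[
q(\s^1,\tau)^2\le\frac1j+2u+
\sum_{a=2}^L\bigl|q(\s^1,\tau)^2-q(\s^a,\tau)^2\bigr| .
\]
By eq.~(\ref{weak}), $\limsup_NQ_N(K/N)\le1/j+3u+CLK^{-1/4}$. We let
$K\to\infty$, and then $j\to\infty$ and $u\to0$.

\medskip\noindent
\emph{In the SK model at any temperature $0<T<1$,}
\begin{equation}
\lim_{K\to\infty}\limsup_{N\to\infty}Q_N(K/N)=0 .
\label{mainsk}
\end{equation}

\section{Finite-size scaling results}

We now consider any of the three cases covered by eqs.~(\ref{main}),
(\ref{mainzero}) and (\ref{mainsk}). We say that the system is in the
\emph{spin-glass phase} if
\begin{equation}
\liminf_{N\to\infty}Q_N(0)>0 .
\label{phase}
\end{equation}
This holds in the SK model for $0<T<1$, where $Q_N(0)\to\int q^2\mu(dq)$. It
holds in the FC model at $T=0$ for $c>1$, where $Q_N(0)$ tends to the square
of the density of the giant component.

For the FC model at $T>0$, the usual comparison with the ground state energy
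gives a sufficient condition. Let $y$ be the value of $\av{12}$ at $J_{12}=0$,
so that $(1-c/N)\E y^2\le Q_N(0)$. Let $J$ have law $p$, independently of $y$,
and put $t=\tanh\beta J$. Averaging over the sign of $J$,
\[
\E\av{-H}=\frac{c(N-1)}2\,\E\Bigl[J\,\frac{t+y}{1+ty}\Bigr]
=\frac{c(N-1)}2\,\E\Bigl[Jt\,\frac{1-y^2}{1-t^2y^2}\Bigr]
\ge\frac{c(N-1)}2\,\E[Jt]\,(1-\E y^2).
\]
The bound on the maximum of $2^N$ sub-Gaussian variables gives
$\E\max(-H)\le N\sqrt{c\Delta\log2}$. Hence eq.~(\ref{phase}) holds if
$c\,(\E[Jt])^2>4\Delta\log2$. For $J=\pm1$ this reads
$c\tanh^2\beta>4\log2$.

\subsection{The scaling variable}

In the FC model, the probability that any bond at all is reversed is at most
$cK/2$. In the SK model, we use $1-\rho^{|S|}\le2r|S|$ and
$|D_e\av{12}|\le\beta w_e$ in eq.~(\ref{moments}). In both cases
\begin{equation}
0\le Q_N(0)-Q_N(K/N)\le CK .
\label{stable}
\end{equation}

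Take $A=\av{12}$, and let $\nu_N$ be the probability measure which gives the
point $k/N$ the mass $\E\sum_{|S|=k}\hat A(S)^2/\E A^2$. In the spin-glass
phase, eqs.~(\ref{form}) and (\ref{moments}) give, at fixed $K$,
\[
a_N(K/N)=\int\exp(-2Kx)\,\nu_N(dx)+o(1).
\]
Eq.~(\ref{stable}) for small $K$ prevents mass of $\nu_N$ from escaping to
infinity. Our chaos results for large $K$ prevent any limit of $\nu_N$ from
having mass at zero. Thus every sequence of sizes has a subsequence along
which
\begin{equation}
a_N(K/N)\longrightarrow f(K)=\int\exp(-2Kx)\,\nu(dx)\qquad
\text{for all }K\ge0,
\label{scaling}
\end{equation}
where $\nu$ is a probability measure on $(0,\infty)$. Any such $f$ is
continuous and decreases strictly from $1$ to $0$. Since $a_N$ is monotone,
the threshold is determined exactly.

\medskip\noindent
\emph{In the spin-glass phase, in each of the three cases and for any sequence
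$r_N\in[0,\frac12]$,}
\begin{equation}
a_N(r_N)\to0\iff Nr_N\to\infty,\qquad\quad
a_N(r_N)\to1\iff Nr_N\to0 .
\label{threshold}
\end{equation}

In particular $a_N\to0$ when $Nr^2$ is held at any positive value. The law
$a=f(Nr^2)$ of \cite{AFR} therefore cannot hold asymptotically with a
nontrivial $f$.

\subsection{The scaling function of the SK model}

In the SK model no subsequence is needed, because the moments of $\nu_N$
converge. With $A=\av{12}$, eq.~(\ref{deriv}) gives
\[
\E\sum_S|S|(|S|-1)\cdots(|S|-k+1)\,\hat A(S)^2
=\sum_{e_1,\dots,e_k\ {\rm distinct}}\E\bigl(D_{\{e_1,\dots,e_k\}}A\bigr)^2 .
\]
Each term on the right is $O(N^{-k})$. In all but $O(N^{2k-1})$ of them, the
bonds are disjoint from each other and from the sites $1,2$. For these, the
argument of eq.~(\ref{box}) gives the value
$\beta^{2k}N^{-k}(\E\kappa_{k+1}^2+O(N^{-1/2}))$.

To evaluate $\E\kappa_{k+1}^2$, we average over all values of its $2k+2$ site
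indices, which causes an error $O(1/N)$. We expand both cumulants into
products of thermal averages and give each average its own replica. Every pair
of indices then produces a factor $q_{ab}^2$. The result is the average of a
fixed polynomial in the $q_{ab}^2$, and it converges by \cite{AL}. Therefore
\begin{equation}
M_k:=\lim_{N\to\infty}\int x^k\,\nu_N(dx)
=\Bigl(\frac{\beta^2}2\Bigr)^k\lim_{N\to\infty}
\frac{\E\kappa_{k+1}^2}{\E\kappa_1^2}.
\label{mk}
\end{equation}
The bound on cumulants gives $M_k^{1/(2k)}\le Ck$, so
$\sum_kM_k^{-1/(2k)}=\infty$. By Carleman's criterion on the half line, these
moments determine $\nu$.

\medskip\noindent
\emph{In the SK model at $0<T<1$, eq.~(\ref{scaling}) holds along the full
sequence of sizes. The function $f$ is determined by the Parisi measure
through eq.~(\ref{mk}).}

\subsection{Equilibrium states of the finite connectivity model}

A bounded number of bonds changes the Gibbs weights only by bounded factors.
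The states which dominate after the perturbation must therefore have been
present before it. Let $r=K/N$ and let $W$ be the sum of the moduli of the
reversed bonds, so that $\E W\le CK$. The two Hamiltonians differ by at most
$2W$. At $T>0$ the perturbed Gibbs measure is thus at most $\exp(4\beta W)$
times the original one, and for every $u>0$
\[
\av{\mathbf 1_{|q|\le u}}_0\ge\exp(-4\beta W)\,
\bigl(1-\av{q^2}_r/u^2\bigr).
\]
For $\epsilon<\frac12$, Markov's inequality shows that the left side is less
than $\epsilon$ with probability at most
$2Q_N(K/N)/u^2+CK/\log(1/2\epsilon)$. We let $N\to\infty$, then
$\epsilon\to0$, and then $K\to\infty$, using eq.~(\ref{main}).

\medskip\noindent
\emph{In the unperturbed FC model at any $T>0$, for every $u>0$,}
\begin{equation}
\lim_{\epsilon\to0}\limsup_{N\to\infty}
\Prob\bigl(\av{\mathbf 1_{|q|\le u}}_0<\epsilon\bigr)=0 .
\label{zero}
\end{equation}

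In particular, zero belongs to the support of every limiting overlap
distribution. In the spin-glass phase, choose $u$ with $Q_N(0)\ge4u^2$ for
large $N$. Then $\av{q^2}_0\ge2u^2$ with probability at least $2u^2$. By
eq.~(\ref{zero}), for a suitable $\epsilon$ this inequality and
$\av{\mathbf 1_{|q|\le u}}_0\ge\epsilon$ hold together with probability at
least $u^2$. On that event the thermal variance of $q^2$ is at least
$\epsilon u^4$. Hence
\begin{equation}
\liminf_{N\to\infty}\E\bigl[\av{q^4}_0-\av{q^2}_0^2\bigr]>0 .
\end{equation}
Replica symmetry is thus broken wherever eq.~(\ref{phase}) holds at $T>0$. The
phase cannot consist of a single pair of states related by spin reversal.

At $T=0$, a perturbed ground state lies at most $4W$ above the ground state
energy of the original system. Moreover, $\av{q^2}_r$ is the sum of the
squares of the contributions of the components to $q$. Under the hypotheses of
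eq.~(\ref{mainzero}), and for $c>1$, we conclude the following. For every
$u>0$, the energy needed to bring the overlap with the ground state on the
giant component below $u$ in absolute value stays bounded in probability as
$N\to\infty$.

\section{Conclusions}

We have proved that chaos against sign reversals sets in at $r\sim1/N$ in the
spin-glass phase of the FC and SK models. This agrees with the predictions of
\cite{KB,ASP} and corrects the scaling variable of \cite{AFR}. It also
confirms the mechanism described in \cite{AFR}, a reshuffling of states with
nearly equal free energies. In the FC model the existence of these states is a
consequence of the proof and not an input. The argument at positive
temperature uses only gauge invariance, the sparsity of the lattice and the
identity (\ref{identity}).

Several questions remain open. We do not expect the logarithm in
eq.~(\ref{main}) to be optimal, since the replica calculation for the SK model
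suggests a power of $Nr$ \cite{ASP}. At fixed $r$ the bound of \cite{CKS} is
stronger than ours, and it is uniform in the temperature. For the FC model we
have obtained the scaling function only along subsequences, and our sufficient
condition for eq.~(\ref{phase}) does not reach the expected transition
temperature.

Our probes need weak effective bonds, so we have not treated $\pm J$ couplings
at zero temperature or lattices of fixed connectivity. Nor do our results
address the law $a=f(Nr^3)$ proposed in \cite{AFR} at the critical point.
Finally, small subgraphs of a finite-dimensional lattice can branch freely, so
the chaos exponent of short-ranged models will require a different idea.

\end{document}
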